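\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate,booktabs}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\Rea}{\mathrm{Re}}
\newcommand{\Ere}{E_+^{\mathrm{re}}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Smash}{\wedge}
\newcommand{\dfn}{\textbf}
\DeclareMathOperator{\Ext}{Ext}
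\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Motivic stable stems modulo nilpotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the motivic stable homotopy ring of an arbitrary field, away from
the characteristic, up to nilpotent elements and passage to powers. In positive
Milnor-Witt stems it agrees with the classical Adams-Novikov $E_2$-page if the
field is not formally real, and with an explicit ideal of that page otherwise.
Over $\R$, or any formally real field, the $2$-primary part agrees with the
cohomology of the classical Steenrod algebra.
\end{abstract}

\maketitle

\section{Introduction}

Dugger and Isaksen \cite{DI17} proved that the $2$-completed $\R$-motivic and
$\Z/2$-equivariant stable stems coincide in a range of stems $s$ and weights $w$.
Belmont, Guillou, and Isaksen \cite{BGI21} enlarged the range to $2w-s<5$, with
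one exceptional degree. This paper describes the multiplicative structure that
lies beyond that range, over $\R$ and over every other field.

In topology, all torsion elements are nilpotent. This is Nishida's theorem
\cite{Nis73} for the classical stable stems and Iriye's theorem \cite{Iri83} for
the equivariant ones. The motivic statement is false, and one would like to know
what replaces it \cite{Hor18,IO20,Mor26}. We give an answer in the style of
Quillen's description of the cohomology of a finite group.

\subsection{Motivic homotopy groups}

Let $k$ be a field. We invert its exponential characteristic $e$ throughout.
Write $\pi_{s,w}(k)$ for the group $[S^{s,w},S^{0,0}]$ of motivic stable maps over
$k$. These groups are not completed. The \dfn{Milnor-Witt degree} of an element
of $\pi_{s,w}(k)$ is $s-w$. By Morel's theorems \cite{Mor12}, the groups of
negative Milnor-Witt degree vanish, and those of degree zero form the Milnor-Witt
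$K$-theory of $k$. What remains is the ideal
\[
\pi_+(k)=\bigoplus_{s>w}\pi_{s,w}(k).
\]

Some non-nilpotent elements of positive Milnor-Witt degree are known over $\C$.
Examples are $\mu_9$ in degree $(9,5)$ \cite{AM17} and $\kappa_1$ in degree
$(32,18)$ \cite{Isa19,IO20}. Also over $\C$, Andrews \cite{And18}, Gheorghe
\cite{Ghe17}, and Krause \cite{Kra18} have studied periodicities with no
classical counterpart. The effect of inverting the Hopf map $\eta$ is known over
all fields of characteristic different from $2$ \cite{BH20}. Bachmann, Burklund,
and Xu \cite{BBX25} express the completed stable stems of a large class of fields
in terms of the Adams-Novikov spectral sequence, including its unknown
differentials. Our description is coarser, but it holds for all fields and
involves no differentials.

\subsection{Ext groups}

Let
\[
E^{f,w}=\Ext^{f,2w}_{\MU_*\MU}(\MU_*,\MU_*)[1/e]
\]
be the classical Adams-Novikov $E_2$-page, and let $E_+$ be the sum of the groups
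with $w>f$. Each of these groups is finite. The Chow $t$-structure of Bachmann,
Kong, Wang, and Xu \cite{BKWX22} provides a ring map
\[
\psi\colon \pi_{s,w}(k)\ra E^{2w-s,w}.
\]
It sends $\eta$ to $\alpha_1$ and $\pi_+(k)$ into $E_+$. Over $\C$ it is the
inclusion of the bottom cell of the cofiber of $\tau$ \cite{GWX21}, up to
completion. Let $\Ere$ be the ideal spanned by the homogeneous $x$ in $E_+$ for
which $\alpha_1x$ is nilpotent.

Two further ring maps are relevant at the prime $2$. Let $A^{f,w}$ be the
cohomology of the classical mod $2$ Steenrod algebra in filtration $f$ and
internal degree $w$. Let $A_+$ be its part in positive stems, that is, with $w>f$.
Reduction modulo $(2,v_1,v_2,\ldots)$ gives a map
\[
r\colon E^{f,w}\ra A^{f,w}.
\]
Restriction to the automorphism $[-1]$ of a formal group gives a map
\[
\theta\colon E_+\ra \eta v_1\F_2[\eta,v_1]
\]
that sends $\alpha_{2j+1}$ to $\eta v_1^{2j}$; see Section \ref{sctn:Ext}.

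\subsection{The comparison}

A map of bigraded rings, possibly without unit, is an
\dfn{$N$-isomorphism} if every homogeneous element of its kernel is nilpotent and
every homogeneous element of its target has a power in its image. Our main result
is this.

\begin{thm}
\label{th:main}
Let $k$ be any field.
\begin{enumerate}[(a)]
\item If $k$ is not formally real, then $\psi\colon\pi_+(k)\ra E_+$ is an
$N$-isomorphism.
\item If $k$ is formally real, then $\psi$ takes $\pi_+(k)$ into $\Ere$, and
$\psi\colon\pi_+(k)\ra\Ere$ is an $N$-isomorphism.
\end{enumerate}
\end{thm}

Thus, apart from its characteristic, the only feature of $k$ that is visible here
is whether $-1$ is a sum of squares. At the prime $2$ the answer can be made
explicit.

\begin{thm}
\label{th:two}
Suppose that $k$ does not have characteristic $2$.
\begin{enumerate}[(a)]
\item If $k$ is not formally real, then
$(r\psi,\theta\psi)\colon \pi_+(k)_{(2)}\ra A_+\times\eta v_1\F_2[\eta,v_1]$ is an
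$N$-isomorphism.
\item If $k$ is formally real, then $r\psi\colon\pi_+(k)_{(2)}\ra A_+$ is an
$N$-isomorphism.
\end{enumerate}
\end{thm}

The map in (b) takes the $n$th Milnor-Witt stem to the $n$-stem of the classical
Adams $E_2$-page. Palmieri \cite{Pal99} has identified that page, up to
$N$-isomorphism, with an explicit ring of invariants.

\begin{ex}
The classical classes $d_0$, $e_0$, and $g$ are not nilpotent in $A_+$. Hence there
are non-nilpotent elements over $\Q$ in degrees that are multiples of $(32,18)$,
$(38,21)$, and $(44,24)$. In contrast, a power of the class $\alpha_5$, which
detects $\mu_9$, lies in the image of $\psi$ over a field of characteristic
different from $2$ exactly when that field is not formally real.
\end{ex}

We draw two consequences in Section \ref{sctn:examples}. The second shows how much
equivariant realization loses outside the range of \cite{DI17,BGI21}.

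\begin{cor}
\label{cor:independent}
If $k$ does not have characteristic $2$, then $\pi_+(k)$ contains infinitely many
torsion elements that are algebraically independent over $\F_2$ in
$\pi_{*,*}(k)/2$.
\end{cor}

\begin{cor}
\label{cor:realization}
For every $\lambda<2$, the kernel of the realization map
$\hat\pi^{\R}_{*,*}\ra\hat\pi^{\Z/2}_{*,*}$ of $2$-completed stable stems contains
a non-nilpotent element in a degree $(s,w)$ with $w>0$ and $s>\lambda w$.
\end{cor}

We do not determine which power of a given class lies in the image of $\psi$. We
also do not make the odd-primary part of $E_+$ explicit; see \cite{Pal26} for
progress on the corresponding question about the Steenrod algebra. For the stable
stems completed at the characteristic, see \cite{BH26}.

The proof of Theorem \ref{th:main} uses two finite complexes at each prime $p$.
The first, $W$, is the cofiber of a $\tau$-self-map of Bachmann, Elmanto, and
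{\O}stv{\ae}r \cite{BEO20}. Its Postnikov tower in the Chow $t$-structure is
finite. This fact controls the kernel of $\psi$, once a geometric argument has
disposed of the rational classes. It also lets us lift powers of a class $x$ in
$E_+$ to $W$. The second complex, $Z$, is chosen so that $x$ acts nilpotently on
it and so that $W$ and $Z$ together generate the sphere. We then glue the lift on
$W$ to the zero class on $Z$. For a formally real field, $Z$ must have rationally
non-trivial real points, and this accounts for the difference between (a) and (b).

The complexes $Z$ come from J.\ H.\ Smith's idempotents. Their use, and the device
of taking powers to remove obstructions, follow Hopkins and Smith \cite{HS98}.
Palmieri \cite{Pal99} and Krause \cite{Kra18} used related vanishing line arguments
for the Steenrod algebra and over $\C$, respectively.

\subsection{Notation}

The following notation is in force throughout.
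\begin{itemize}
\item $\SH(k)$ is the motivic stable homotopy category with $e$ inverted, and $S$
is its sphere spectrum.
\item $\cC(k)$ is the localizing subcategory generated by the spheres $S^{s,w}$.
A \dfn{finite} object is a compact object, and $DX$ is the dual of a finite
object $X$.
\item $\rho$ is the element of $\pi_{-1,-1}(k)$ given by $-1$.
\item $\Ext^{f,w}(N)$ is the cohomology of a comodule $N$ over $\BP_*\BP$, in
filtration $f$ and internal degree $2w$. We call $w$ the weight.
\item $I_n$ is the ideal $(p,v_1,\ldots,v_{n-1})$ of $\BP_*$, for
$0\leq n\leq\infty$.
\item $P_*=\F_p[\xi_1,\xi_2,\ldots]$ is the Hopf algebra $\BP_*\BP/I_\infty$, and
$\Ext_P$ is cohomology over it. For $p=2$, it is the dual Steenrod algebra with
weight as its degree, so $\Ext(\BP_*/I_\infty)=\Ext_P(\F_2)=A$.
\item If $x$ is a homotopy element of a commutative ring object $R$, then $x$ is
\dfn{nilpotent on} a finite object $Y$ if $R[x^{-1}]\Smash Y$ vanishes.
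Equivalently, $x$ has nilpotent image in $\pi_{*,*}(R\Smash Y\Smash DY)$.
\end{itemize}

Since $e$ is inverted, $\SH(k)$ does not change when $k$ is replaced by its perfect
closure \cite{EK20}. We therefore apply results about perfect fields without
further comment.

\section{The Chow $t$-structure and realization}
\label{sctn:Chow}

The \dfn{Chow degree} of $(s,w)$ is $s-2w$. The Chow $t$-structure on $\cC(k)$ is
the one whose connective objects are generated by the spheres $S^{2i,i}$ under
colimits and extensions. An object is $n$-truncated exactly when its homotopy
groups vanish in Chow degrees greater than $n$. Connective objects are closed under
smash products, so the truncations $\tau_{\leq j}S$ are commutative algebras.
Smashing with a finite object changes bounds on connectivity and truncation by at
most a constant. Put $B=\tau_{\leq 0}S$. Every object of the heart is a $B$-module.

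\begin{thm}[\cite{BKWX22}]
\label{thm:BKWX}
The functor $\MGL_{2*,*}$ identifies the heart with the category of evenly graded
$\MU_*\MU[1/e]$-comodules. This extends to a symmetric monoidal equivalence between
$B$-modules in $\cC(k)$ and Hovey's stable category of such comodules. For a
comodule $N$, we have
$\pi_{s,w}N=\Ext_{\MU_*\MU}^{2w-s,2w}(\MU_*,N)$.
\end{thm}

The map $\psi$ is induced by $S\ra B$. It commutes with field extensions, because
the identification of $\MGL_{2*,*}$ with $\MU_*[1/e]$ does. After localizing at $p$
we use $\BP$ in place of $\MU$.

For the rest of this section, $k$ is finitely generated over its prime field, $p$ is
a prime different from $e$, and all spectra are $p$-local. The field $k(\sqrt{-1})$
then has finite $p$-cohomological dimension, and so does $k$ if $p$ is odd. We need
four known results.

\begin{thm}
\label{thm:inputs}
\mbox{}
\begin{enumerate}[(a)]
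\item \cite{Bac18} Each ordering $\sigma$ of $k$ gives a colimit-preserving symmetric
monoidal functor $\Rea_\sigma$ from $\SH(k)$ to spectra, taking $S^{s,w}$ to
$S^{s-w}$. If $\rho$ acts invertibly on $X$ and $\Rea_\sigma X=0$ for all $\sigma$,
then $X=0$.
\item \cite{Bac21} \'Etale realization over $\bar k$ is a colimit-preserving
symmetric monoidal functor $\Rea_p$ from $\SH(k)$ to $p$-complete spectra, taking
$S^{s,w}$ to $S^s$. If $\Rea_pX=0$, then the \'etale localization of $X/p$ is zero.
\item \cite{BEO20} For suitable positive $a$, $b$, and $n$, the spectrum
$M=S/(p^a,\rho^b)$ has a self-map $\tau\colon\Sigma^{0,-n}M\ra M$ such that
$M\Smash X\ra M[\tau^{-1}]\Smash X$ is an \'etale localization for every $X$.
\item The map from $S/(p,\rho)$ to its $\MGL$-nilpotent completion is an isomorphism
on $\pi_{*,*}$.
\end{enumerate}
\end{thm}

In (d), the $\MGL$-nilpotent completion is the $\eta$-completion by \cite{Man18}. If
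$p$ is odd, then $\eta$ acts trivially on $S/\rho$. If $p=2$, then $\eta$-completion
does not change the homotopy groups of $S/2$, by \cite[Theorem 1]{HKO11} and
\cite[Section 5]{BH20}.

Let $W$ be the cofiber of the map $\tau$ in (c). It is a finite object of $\cC(k)$.

\begin{lemma}
\label{lem:bounded}
The spectrum $W$ is bounded in the Chow $t$-structure.
\end{lemma}

\begin{proof}
It is bounded below because it is finite. For the upper bound, we first show that
$\pi_{s,w}(H\Z\Smash W)$ vanishes for all but finitely many $(s,w)$.

The spectrum $H\Z\Smash M$ is built from finitely many shifts of $H\F_p/\rho$. By the
norm residue theorem \cite{Voe11}, the group $H^i(k;\F_p(j))$ maps isomorphically to
Galois cohomology for $i\leq j$, and it vanishes for $i>j$. Hence
$\pi_{s,w}(H\Z\Smash M)$ vanishes for $s\gg0$ and for $s-w\ll0$. It also vanishes for
$s\ll0$. This is clear if $k$ has finite $p$-cohomological dimension. Otherwise
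$p=2$, and the long exact sequence for the extension $k(\sqrt{-1})/k$ shows that
multiplication by $\rho$ is bijective on Galois cohomology in high degrees. The same
three vanishing statements follow for $H\Z\Smash W$.

For $s-w\gg0$, the map from $H\Z\Smash M$ to its \'etale localization is an
isomorphism on $\pi_{s,w}$. By Theorem \ref{thm:inputs}(c), $\tau$ acts bijectively
in this range, so $\pi_{s,w}(H\Z\Smash W)$ vanishes there too. The four bounds leave
finitely many bidegrees. Let $c$ be at least the Chow degree of each of them.

The $q$th slice of $\MGL$ is a sum of copies of $\Sigma^{2q,q}H\Z$, and the $q$th
effective cover of $\MGL$ has no homotopy in Milnor-Witt degrees less than $q$
\cite{Hoy15}. It follows that $\MGL\Smash W$ is $c$-truncated. So is
$\MGL^{\Smash j}\Smash W$ for all $j\geq1$, because it is a sum of shifts of
$\MGL\Smash W$ of Chow degree zero. The totalization of these spectra therefore has
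no homotopy in Chow degrees greater than $c$. It has the same homotopy groups as $W$
by Theorem \ref{thm:inputs}(d).
\end{proof}

\begin{prop}
\label{prop:conservative}
Suppose that $X\Smash W$, $\Rea_pX$, and $X[1/p]$ vanish, and that $\Rea_\sigma X$
vanishes for every ordering $\sigma$. Then $X=0$.
\end{prop}

\begin{proof}
Since $X\Smash W=0$, we have $M\Smash X\simeq M[\tau^{-1}]\Smash X$. This is zero by
parts (b) and (c) of Theorem \ref{thm:inputs}. Thus $\rho$ acts invertibly on
$X/p^a$, and $X/p^a=0$ by part (a). Hence $X\simeq X[1/p]=0$.
\end{proof}

\section{Nilpotent elements}
\label{sctn:nilpotent}

In this section $k$ is arbitrary. The rational motivic cohomology of $k$ is unknown
in general, but its nilpotence is accessible by the method of Voevodsky's theorem on
algebraically trivial cycles \cite{Voe95}.

\begin{lemma}
\label{lem:rational}
Every homogeneous element of $\pi_+(k)$ has a power of finite additive order.
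\end{lemma}

\begin{proof}
For $s>w$, the group $\pi_{s,w}(k)\otimes\Q$ is $H^{-s}(k;\Q(-w))$ by
\cite{CD19,ALP17}. This vanishes unless $w<0$. So we must show that every class in
$H^i(k;\Q(j))$ with $j\geq1$ is nilpotent. By graded commutativity we may assume that
$i$ is even. By transfers we may assume that $k$ is algebraically closed.

Let $F$ be the algebraic closure of the prime field in $k$. The class is the value
$z(u_1)$ of some $z$ in $H^i(U;\Q(j))$, where $U$ is a smooth connected $F$-variety
and $u_1$ is a $k$-point of $U$. Choose an $F$-point $u_0$. By the calculations of
Borel and Quillen, $H^i(F;\Q(j))$ vanishes for $j\geq1$ and $i\neq1$. Thus $z(u_0)=0$.

There is a smooth connected affine curve $C$ over $k$ with a map to $U_k$, and points
$c_0$ and $c_1$ of $C$ lying over $u_0$ and $u_1$. The rational motive of $C$ is
$\Q\oplus M_1$, where $M_1$ is the motive defined by the generalized Jacobian, and
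$\Sym^nM_1=0$ for large $n$ \cite{AEH15}. The cycle $c_1-c_0$ has degree zero, so it
is a map $\gamma\colon\Q\ra M_1$. Its $n$th tensor power is invariant under the
symmetric group. It therefore factors through $\Sym^nM_1$ and vanishes. Hence
$z(u_1)^n=z^{\otimes n}\circ\gamma^{\otimes n}=0$.
\end{proof}

\begin{prop}
\label{prop:kernel}
Let $\alpha$ be a homogeneous element of $\pi_+(k)$. If $\psi(\alpha)$ is nilpotent,
then so is $\alpha$.
\end{prop}

\begin{proof}
The element $\alpha$ is defined over a finitely generated subfield, so we may assume
that $k$ is finitely generated. By Lemma \ref{lem:rational} we may assume that
$\alpha$ is torsion. Its primary components are integer multiples of $\alpha$, and
their pairwise products vanish. So we may assume that $\alpha$ has $p$-power order.

Let $X$ be the telescope $S_{(p)}[\alpha^{-1}]$. Then $X[1/p]=0$. The realizations of
$\alpha$ are torsion elements of classical stable stems, so they are nilpotent
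\cite{Nis73}. Thus $\Rea_pX$ and all $\Rea_\sigma X$ vanish. By hypothesis
$X\Smash B=0$, so $X$ smashes to zero with every $B$-module. By Lemma
\ref{lem:bounded}, $W$ is a finite extension of $B$-modules, and hence
$X\Smash W=0$. Proposition \ref{prop:conservative} gives $X=0$.
\end{proof}

\section{Smith complexes and vanishing lines}
\label{sctn:Smith}

We now construct the complexes $Z$. Fix a prime $p\neq e$ and localize at $p$.

Let $U$ be one of the suspension spectra $\PP^N_+$ and $\HP^N_+$, where $\HP^N$ is the
quaternionic projective space of Panin and Walter \cite{PW10}. The first has cells
$S^{2i,i}$ and the second has cells $S^{4i,2i}$, for $0\leq i\leq N$. In both cases
$B\Smash U$ lies in the heart. It is dual to the comodule $\BP^*[x]/x^{N+1}$ in the
first case and to $\BP^*[b]/b^{N+1}$ in the second. Here $x$ is the coordinate on the
formal group and $b=x\cdot[-1](x)$.

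Put $m=N+1$. Consider the Young diagram with rows of lengths $(p-1)m$,
$(p-1)(m-1)$, \ldots, $p-1$, and let $d$ be its size. None of its hook lengths is
divisible by $p$, so its normalized Young symmetrizer is an idempotent $\varepsilon$
in $\Z_{(p)}[\Sigma_d]$. This is Smith's idempotent \cite[Appendix C]{Rav92}. If $V$
is an $m$-dimensional vector space over $\Q$ or $\F_p$, then
$\varepsilon V^{\otimes d}$ is non-zero. Over $\F_p$ it is the Steinberg module of
$GL(V)$, up to a determinant twist. It is therefore projective over the first
Frobenius kernel of $GL(V)$ \cite[II.3.18 and II.10.2]{Jan03}.

Define $Z(U)$ to be the summand $\varepsilon U^{\Smash d}$ of $U^{\Smash d}$. Let
$L(U)$ be the comodule $B\Smash Z(U)$, which is finitely generated and free over
$\BP_*$. Let $\bar L(U)$ be the $P_*$-comodule $L(U)/I_\infty$.

\begin{lemma}
\label{lem:generate}
Let $k$ be finitely generated. Suppose that $U=\HP^N_+$, or that $k$ is not formally
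real and $U=\PP^N_+$. If $X\Smash W=0$ and $X\Smash Z(U)=0$, then $X=0$.
\end{lemma}

\begin{proof}
The spectrum $\Rea_pU$ has $m$ cells, all of even dimension. The same is true of
$\Rea_\sigma\HP^N_+$ for every ordering $\sigma$, and in the other case there are no
orderings. Hence all of the realizations of $Z(U)$ have non-zero torsion-free homology
concentrated in even degrees. In particular, $\Rea_\sigma Z(U)$ is finite of type $0$,
and $\Rea_pZ(U)/p$ is finite of type $1$. The thick subcategory theorem \cite{HS98}
now gives $\Rea_\sigma X=0$ and $\Rea_pX=0$.

The Euler characteristic $\chi$ of $Z(U)$ lies in $\pi_{0,0}(k)_{(p)}=GW(k)_{(p)}$. Its
rank and signatures are the Euler characteristics of the realizations, so they are
positive. Therefore $\chi$ is a unit in $GW(k)\otimes\Q$. It factors through
$Z(U)\Smash DZ(U)$, so it acts as zero on $X$. Thus $X[1/p]=0$, and Proposition
\ref{prop:conservative} applies.
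\end{proof}

For $j<i$, let $P_i^j$ be the Milnor basis element dual to $\xi_i^{p^j}$. We use the
vanishing theorem of Anderson and Davis \cite{AD73} for $p=2$, and of Miller and
Wilkerson \cite{MW81} for odd $p$, in the following form. For every $\lambda$ there is
a finite set of elements $P_i^j$ with this property: if a finite $P_*$-comodule $V$ is
free over $\F_p[P_i^j]/(P_i^j)^p$ for each of them, then there is a constant $c$ such
that $\Ext_P^{f,w}(V)=0$ for $w<\lambda f-c$.

\begin{lemma}
\label{lem:vanishing}
Suppose that $U=\PP^N_+$, or that $p$ is odd and $U=\HP^N_+$. Fix $\lambda$. For all
large $N$ there is a constant $c$ such that
\[
\Ext_P^{f,w}(\End\bar L(U)\otimes Q)=0 \qquad\text{for } w<\lambda f-c
\]
whenever $Q$ is a $P_*$-comodule concentrated in non-negative weights.
\end{lemma}

\begin{proof}
Fix $j<i$, and let $T$ be the quotient Hopf algebra $\F_p[\xi_i]/\xi_i^{p^{j+1}}$ of
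$P_*$. Its sub-Hopf algebra generated by $\xi_i^{p^j}$ is the coordinate ring of the
group scheme $\alpha_p$. Over $T$, the coaction on $\F_p[x]$ sends $x^{p^j}$ to
$x^{p^j}+\xi_i^{p^j}x^{p^{i+j}}$ and fixes $x^{p^{i+j}}$. So these two classes span a
$T$-subcomodule on which the coaction comes from a non-trivial action of $\alpha_p$.
If $p$ is odd, their three products span a subcomodule of $\F_p[b]=\F_p[x^2]$ with the
same property.

Let $V$ be $(B\Smash U)/I_\infty$. After dualizing, we see that for large $N$ it has a
filtration by $T$-subcomodules whose associated graded $V'$ is a non-trivial
representation of $\alpha_p$. Then $\alpha_p$ embeds in the first Frobenius kernel of
$GL(V')$, so $\varepsilon(V')^{\otimes d}$ is projective over $\alpha_p$. This means
that it is free over $\F_p[P_i^j]/(P_i^j)^p$. It is the associated graded of a
filtration on $\bar L(U)=\varepsilon V^{\otimes d}$, so $\bar L(U)$ is free as well.

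For large $N$, the vanishing theorem now gives the required line for
$\Ext_P(\bar L(U))$. The comodule $\End\bar L(U)\otimes Q$ is a filtered union of
finite extensions of shifts of $\bar L(U)$. The shifts are bounded below independently
of $Q$, and the lemma follows.
\end{proof}

\begin{prop}
\label{prop:nil-on-Z}
Let $x$ be a homogeneous element of $(E_+)_{(p)}$, and let $U$ be as in Lemma
\ref{lem:vanishing}. For large $N$, the class $x$ is nilpotent on $Z(U)$.
\end{prop}

\begin{proof}
Let $x$ have degree $(f,w)$. We may assume that $x\neq0$, so that $f>0$. Apply Lemma
\ref{lem:vanishing} with $\lambda>w/f$, and let $Q$ be the associated graded of the
$I_\infty$-adic filtration on $\BP_*$. The algebraic Novikov spectral sequence
converges from $\Ext_P(\End\bar L(U)\otimes Q)$ to the $p$-completion of
$\Ext(\End L(U))$. The latter is finitely generated over $\Z_{(p)}$ in each degree, so
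it vanishes in degree $(nf,nw)$ for large $n$.
\end{proof}

At the prime $2$, the module $\bar L(\HP^N_+)$ has no such vanishing line, because the
elements $P_i^0$ act trivially on it. A weaker statement is available.

\begin{lemma}
\label{lem:HP}
Let $p=2$, and let $y$ be a homogeneous element of $A_+$. For large $N$, the image of
$y$ in $\Ext_P(\End\bar L(\HP^N_+))$ is nilpotent.
\end{lemma}

\begin{proof}
Let $P'_*=\F_2[\xi_1^2,\xi_2^2,\ldots]$, which is $P_*$ with its weights doubled. Since
$b=x^2$ modulo $I_\infty$, the comodule $\bar L(\HP^N_+)$ is the $P'_*$-comodule obtained
by doubling $\bar L(\PP^N_+)$. For a $P'_*$-comodule algebra $\Lambda$, there is a
multiplicative Cartan-Eilenberg spectral sequence
\[
\Ext^i_{P'}(\Lambda\otimes Q^j)\Rightarrow\Ext_P^{i+j}(\Lambda),
\]
where $Q^j$ is the part of $\F_2[q_0,q_1,\ldots]$ of polynomial degree $j$.

For $\Lambda=\F_2$, the line $i=0$ is $\F_2[q_0]$, which lies in stem zero
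\cite[Section 4.3]{Rav86}. Hence $y$ has filtration $i\geq1$. The image of $y^n$ for
$\Lambda=\End\bar L(\HP^N_+)$ therefore has filtration $i\geq n$. Its weight is $nw$,
where $w$ is the weight of $y$. Apply the doubled form of Lemma \ref{lem:vanishing}
with $\lambda>w$. For large $n$, the spectral sequence is zero in weight $nw$ and
filtrations $i\geq n$.
\end{proof}

\section{Lifting powers}
\label{sctn:lifting}

The next lemma carries out the gluing. We will use it in $\cC(k)_{(p)}$ and in the
category of $B_{(p)}$-modules. Let $\mathbf 1$ be the unit of either category.

\begin{lemma}
\label{lem:lifting}
Let $\cdots\ra R_1\ra R_0$ be a tower of commutative algebras in which each map is a
square-zero extension by an $R_0$-module. Let $F_j$ be the fiber of $\mathbf 1\ra R_j$.
Suppose that $Y$ and $Z$ are finite objects such that:
\begin{enumerate}[(i)]
\item the tower $\{F_j\Smash Y\}$ is pro-zero.
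\item if $X\Smash Y=0$ and $X\Smash Z=0$, then $X=0$.
\end{enumerate}
If $x$ in $\pi_{s,w}R_0$ has finite additive order and is nilpotent on $Z$, then a power
of $x$ lies in the image of $\pi_{*,*}\mathbf 1$.
\end{lemma}

\begin{proof}
Let $J$ be the fiber of the unit map $\mathbf 1\ra Z\Smash DZ$. The map $J\Smash Z\ra Z$
is null. The finite objects $X$ for which the tower
$\{F_j\Smash J^{\Smash j}\Smash X\}$ is pro-zero form a thick ideal. This ideal contains
$Z$, and it contains $Y$ by (i). By (ii), the finite localization of $\mathbf 1$ away from
$Y$ and $Z$ is zero. Since $\mathbf 1$ is compact, it lies in the thick ideal generated by
$Y$ and $Z$. We can therefore fix $j$ such that
\[
F_j\Smash J^{\Smash j}\ra F_0
\]
is null.

Next we lift a power of $x$ to $R_j$. After squaring $x$, we may assume that $s$ and $w$
are even, so that no signs occur. Choose $q\geq2$ with $qx=0$. Suppose that $y$ in
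$\pi_{*,*}R_i$ lifts a power of $x$. The obstruction to lifting an element to $R_{i+1}$ is
given by a derivation $\delta$ with values in the homotopy of an $R_0$-module. On that
module $y$ acts as a power of $x$, so
\[
\delta(y^q)=q\,y^{q-1}\delta(y)=0.
\]
By induction, some $y$ in $\pi_{*,*}R_j$ lifts a power of $x$.

The $R_j$-module $R_j$ is a finite extension of $R_0$-modules, so
$R_j[y^{-1}]\Smash Z=0$. The cofiber $C$ of $J^{\Smash j}\ra\mathbf 1$ is a finite
extension of the objects $J^{\Smash i}\Smash Z\Smash DZ$. Hence $R_j[y^{-1}]\Smash C=0$.
After replacing $y$ by a power, we may assume that $y$ maps to zero in
$\pi_{*,*}(R_j\Smash C)$. Then $y$ lifts to $R_j\Smash J^{\Smash j}$.

It follows that the boundary of $y$ in $\pi_{*,*}\Sigma F_j$ lifts to
$\Sigma F_j\Smash J^{\Smash j}$. By the choice of $j$, its image in $\pi_{*,*}\Sigma F_0$
is zero. This image is the obstruction to lifting the corresponding power of $x$ to
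$\mathbf 1$.
\end{proof}

\section{The $2$-primary Ext groups}
\label{sctn:Ext}

This section is purely algebraic, and $p=2$ throughout. We work in the stable category of
$\BP_*\BP$-comodules. Write $K_n$ for $v_n^{-1}\BP_*/I_n$, where $v_0=2$.

Every formal group has the automorphism $[-1]$, which commutes with all isomorphisms of
formal groups. Over an $\F_2$-algebra it acts trivially on the module $\omega$ of invariant
differentials. So a class $x$ in $E^{f,w}$ restricts to an element of
$H^f(\Z/2;\omega^w)=\omega^w$, naturally in the formal group. Such a natural element is a
primitive of $\BP_*/2$. It therefore equals $c\,v_1^w$ for some $c$ in $\F_2$
\cite[Theorem 4.3.2]{Rav86}. Define
\[
\theta(x)=c\,\eta^fv_1^{w-f}.
\]
This is a ring map from $E$ to $\F_2[\eta,v_1^{\pm1}]$, and it takes $E_+$ into
$\eta v_1\F_2[\eta,v_1]$.

The class $\alpha_{2j+1}$ is represented by $(\eta_R(v_1^{2j+1})-v_1^{2j+1})/2$, which is
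$v_1^{2j}t_1$ modulo $2$. The function $t_1$ takes the value $v_1$ on $[-1]$. Thus
$\theta(\alpha_{2j+1})=\eta v_1^{2j}$ for $j\geq0$, and $r(\alpha_{2j+1})=0$ for $j\geq1$.

For $n\geq1$, let $\Gamma_n=\F_{2^n}[u^{\pm1}]$ be the $\BP_*$-algebra that classifies the
Honda formal group of height $n$. Let $\bS_n$ be the automorphism group of this formal
group. Morava's change-of-rings theorem \cite[Chapter 6]{Rav86} gives a multiplicative
isomorphism
\[
\F_{2^n}\otimes\Ext(K_n\otimes\Lambda)\cong H^*(\bS_n;\Gamma_n\otimes\Lambda)
\]
for every comodule algebra $\Lambda$.

\begin{lemma}
\label{lem:Quillen}
Let $\Lambda$ be an associative comodule algebra, and let $z$ be a homogeneous element of
$\Ext(\Lambda)$. If $z$ restricts to zero in $H^*(\{\pm1\};\Gamma_n\otimes\Lambda)$, then
$z$ is nilpotent in $\Ext(K_n\otimes\Lambda)$.
\end{lemma}

\begin{proof}
By continuity, $z$ restricts to zero on an open subgroup $H$ of $\bS_n$ that contains $-1$.
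For all sufficiently small open normal subgroups $H'$ of $\bS_n$, it is inflated from a
class $\bar z$ on $\bS_n/H'$ that restricts to zero on $H/H'$.

The group $\bS_n$ consists of units in a division algebra, so $g^2=1$ implies $g=\pm1$.
Hence the closed sets $\{g\notin H: g^2\in H'\}$ have empty intersection, and one of them is
empty by compactness. For this $H'$, every elementary abelian $2$-subgroup of $\bS_n/H'$
lies in $H/H'$. So $\bar z$ restricts to zero on all of them. It is nilpotent by Quillen's
theorem, which holds with coefficients in any algebra \cite{QV72,Car00}.
\end{proof}

\begin{lemma}
\label{lem:heights}
Let $X$ be an object of the stable category. If $X\Smash\BP_*/I_n=0$ for some finite $n$,
and $X\Smash K_i=0$ for all $i<n$, then $X=0$.
\end{lemma}

\begin{proof}
If $X\Smash\BP_*/I_{i+1}=0$, then $v_i$ acts invertibly on $X\Smash\BP_*/I_i$, which is
therefore $X\Smash K_i$. Use downward induction on $i$.
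\end{proof}

\begin{prop}
\label{prop:detect}
Let $x$ be a homogeneous element of $(E_+)_{(2)}$ with $\theta(x)=0$.
\begin{enumerate}[(a)]
\item If $r(x)$ is nilpotent, then so is $x$.
\item For large $N$, the class $x$ is nilpotent on $Z(\HP^N_+)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L=\BP_*$ in (a). In (b), put $L=L(\HP^N_+)$, with $N$ chosen by Lemma \ref{lem:HP} for
the class $r(x)$. Let $X$ be the ring object $\BP_*[x^{-1}]\Smash\End L$. In both cases
$X\Smash\BP_*/I_\infty=0$. This ring is the colimit of the rings $X\Smash\BP_*/I_n$, so one
of those vanishes by compactness of the unit.

Since $x$ is torsion, $X\Smash K_0=0$. Since $\theta(x)=0$, Lemma \ref{lem:Quillen} with
$\Lambda=\BP_*$ gives $X\Smash K_i=0$ for $i\geq1$. Hence $X=0$ by Lemma \ref{lem:heights}.
\end{proof}

\begin{lemma}
\label{lem:alg-generate}
Let $L=L(\HP^N_+)$. If $X\Smash L=0$, then $X\Smash K_i=0$ for all $i$.
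\end{lemma}

\begin{proof}
Consider the exact sequence
\[
0\ra\BP_*\ra\End L\ra C\ra0
\]
of comodules that are free over $\BP_*$. Let $z$ in $\Ext^1(DC)$ be its class, and regard
$z$ as a class with coefficients in the tensor algebra $\Lambda$ on $DC$. Then $z^j$ is the
map $J^{\Smash j}\ra\BP_*$, where $J=\Sigma^{-1}C$. Because $X\Smash L=0$, this map becomes
an equivalence after smashing with $X$. It is thus enough to show that $z$ is nilpotent in
$\Ext(K_i\otimes\Lambda)$.

For $i=0$, the trace splits the sequence. For $i\geq1$, note that $[-1]$ fixes
$b=x\cdot[-1](x)$. So it acts trivially on $\Gamma_i\otimes\End L$, and the sequence splits
over $\{\pm1\}$ after tensoring with $\Gamma_i$. Now apply Lemma \ref{lem:Quillen}.
\end{proof}

\begin{prop}
\label{prop:Ext-iso}
The map $(r,\theta)\colon(E_+)_{(2)}\ra A_+\times\eta v_1\F_2[\eta,v_1]$ is an
$N$-isomorphism.
\end{prop}

\begin{proof}
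The statement about the kernel is Proposition \ref{prop:detect}(a).

Let $\mu=\eta^av_1^b$ with $a,b\geq1$. The class $\alpha_1^{2a-1}\alpha_{2b+1}$ maps to
$(0,\mu^2)$. So if $(y,\mu')$ is a homogeneous element of the image, then $(y^2,0)$ is in the
image too. It is therefore enough to show that every homogeneous $y$ in $A_+$ has a power in
the image of $r$.

Choose $N$ as in Lemma \ref{lem:HP}, and put $L=L(\HP^N_+)$. Ext commutes with the colimit
$\BP_*/I_\infty$ of the comodules $\BP_*/I_n$. So for some finite $n\geq1$, the class $y$
lifts to a class in $\Ext(\BP_*/I_n)$ that is nilpotent on $L$. We apply Lemma
\ref{lem:lifting} to this lift, with
\[
R_j=\BP_*/I_n^{j+1},\qquad Y=\BP_*/I_n,\qquad Z=L.
\]

The homology of $F_j\Smash Y$ is $\mathrm{Tor}^{\BP_*}_*(I_n^{j+1},\BP_*/I_n)$. It is
concentrated in degrees $0$ through $n$. In each degree it is pro-zero, by the Artin-Rees
lemma over $\Z_{(2)}[v_1,\ldots,v_{n-1}]$. This gives condition (i). Condition (ii) follows
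from Lemmas \ref{lem:heights} and \ref{lem:alg-generate}.
\end{proof}

\section{Homotopy groups}
\label{sctn:homotopy}

We can now construct the non-nilpotent elements and prove the two theorems.

\begin{prop}
\label{prop:lift}
Let $k$ be any field, let $p\neq e$, and let $x$ be a homogeneous element of $E_+$ of
$p$-power order. If $p=2$ and $k$ is formally real, assume that $\theta(x)=0$. Then a power
of $x$ is $\psi(\alpha)$ for some $\alpha$ of $p$-power order in $\pi_+(k)$.
\end{prop}

\begin{proof}
It is enough to construct $\alpha$ over a subfield. If $k$ is formally real, replace it by
$\Q$, and put $U=\HP^N_+$. Otherwise replace it by a finitely generated subfield in which
$-1$ is a sum of squares, and put $U=\PP^N_+$. For large $N$, the class $x$ is nilpotent on
$Z(U)$. This is Proposition \ref{prop:detect}(b) if $p=2$ and $k=\Q$, and Proposition
\ref{prop:nil-on-Z} in the other cases.

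Apply Lemma \ref{lem:lifting} in $\cC(k)_{(p)}$ with
\[
R_j=\tau_{\leq j}S_{(p)},\qquad Y=W,\qquad Z=Z(U).
\]
The Postnikov tower of a connective commutative algebra consists of square-zero extensions
by shifted objects of the heart \cite[Corollary 7.4.1.28]{Lur17}. Condition (ii) is Lemma
\ref{lem:generate}. For condition (i), note that $F_j\Smash W$ is the fiber of
$W\ra R_j\Smash W$. It is bounded above by Lemma \ref{lem:bounded}. The connectivity of
$F_i\Smash W$ tends to infinity with $i$, so $F_i\Smash W\ra F_j\Smash W$ is null for large
$i$.

We obtain an element of $\pi_+(k)_{(p)}$ that maps to a power of $x$. By Lemma
\ref{lem:rational}, some power of it is torsion. That power lies in the $p$-primary torsion
subgroup of $\pi_+(k)$.
\end{proof}

\begin{lemma}
\label{lem:real}
If $k$ is formally real, then $\psi$ takes $\pi_+(k)$ into $\Ere$. Moreover, $\theta$
vanishes on $\Ere$.
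\end{lemma}

\begin{proof}
We may replace $k$ by a real closure, whose Witt ring $\mathrm W(k)$ is $\Z$. Bachmann and
Hopkins \cite{BH20} computed the $2$-local homotopy of $S[\eta^{-1}]$; see also \cite{GI16}
for $k=\R$. In positive Milnor-Witt degrees $4n$ and $4n-1$, it is the kernel and cokernel,
respectively, of multiplication by $8n$ on $\mathrm W(k)_{(2)}$. It vanishes in the other
positive degrees. In our case it therefore vanishes in all positive even degrees.

If $\alpha$ is a homogeneous element of $\pi_+(k)$, it follows that a power of $\eta$
annihilates $\alpha^2$ after localizing at $2$. Since $2\alpha_1=0$, the class
$\alpha_1\psi(\alpha)$ is nilpotent. The second claim holds because $\theta(\alpha_1)=\eta$
and $\F_2[\eta,v_1^{\pm1}]$ is a domain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The homogeneous elements of the kernel are nilpotent by Proposition \ref{prop:kernel}. The
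first assertion of (b) is Lemma \ref{lem:real}.

Let $x$ be a homogeneous element of $E_+$ in case (a), or of $\Ere$ in case (b). Write it as
a finite sum of primary components $x_p$. In case (b), we have $\theta(x_2)=0$ by Lemma
\ref{lem:real}. Proposition \ref{prop:lift} then provides a single $n$ such that each $x_p^n$
lies in the image of $\psi$. The sum of these classes is $x^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Part (a) follows by composing the $N$-isomorphisms of Theorem \ref{th:main}(a) and
Proposition \ref{prop:Ext-iso}.

For (b), Propositions \ref{prop:kernel} and \ref{prop:lift} and Lemma \ref{lem:real} show
that $\psi$ is an $N$-isomorphism from $\pi_+(k)_{(2)}$ to the kernel of $\theta$ on
$(E_+)_{(2)}$. By Proposition \ref{prop:Ext-iso}, the map $r$ is an $N$-isomorphism from that
kernel to $A_+$.
\end{proof}

\begin{remark}
An $N$-isomorphism induces a bijection on homogeneous prime ideals. Theorem \ref{th:main}
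therefore identifies the homogeneous primes of $\pi_{*,*}(k)$ that do not contain $\pi_+(k)$.
The others are the homogeneous primes of Milnor-Witt $K$-theory, which were found by Thornton
\cite{Tho16}.
\end{remark}

\section{Non-nilpotent elements}
\label{sctn:examples}

We recall Palmieri's theorem \cite{Pal99}. Let
\[
D=\F_2[h_{i,j}:0\leq j<i]\big/(h_{i,j}h_{i',j'}: j'\geq i),
\]
where $h_{i,j}$ has filtration $1$ and weight $2^j(2^i-1)$. Arrange the generators in an
infinite matrix $h$, with $h_{i,j}$ in position $(j,i+j)$ and zeros elsewhere. The group
$G=\Spec P_*$ acts on $D$ by $h\mapsto g^{-1}hg$. Here $g$ is the unipotent matrix with
$\xi_i^{2^j}$ in position $(j,i+j)$. The theorem says that restriction to the elementary
sub-Hopf algebras of the Steenrod algebra is an $N$-isomorphism $A\ra D^G$.

Combined with Theorem \ref{th:two}, this shows that every homogeneous invariant with $w>f$ has
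a power that comes from $\pi_+(k)$. By Lemma \ref{lem:rational}, the preimage may be taken to be
torsion.

\begin{proof}[Proof of Corollary \ref{cor:independent}]
It is enough to find infinitely many algebraically independent homogeneous invariants with
$w>f$. The class $h_{2,1}$ is invariant. Where it is non-zero, the relations force $h_{1,0}=0$
and $h_{i,j}=0$ for $j\geq2$. The classes $h_{i,0}$ and $h_{i,1}$ with $i\geq2$ satisfy no
relations there.

On this open set, the entry of $g^{-1}hg$ in position $(1,i+3)$ is $h_{2,1}\xi_i^8$ plus terms
that involve only $\xi_l$ with $l<i$. So over an algebraically closed field there is a unique
$g$ that makes these entries vanish for all $i\geq1$. The entries in row $0$ of the resulting
matrix are invariant and homogeneous, and they lie in the perfection of $D[h_{2,1}^{-1}]$. Raise
them to suitable powers of $2$ and multiply by high powers of $h_{2,1}$. Since $D$ and $G$ are
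reduced, we obtain elements $z_i$ of $D^G$ for $i\geq2$.

On the locus where $h_{l,1}=0$ for all $l\geq3$, the function $z_i$ is a positive power of
$h_{i,0}$ times a power of $h_{2,1}$. Hence the $z_i$ are algebraically independent, and they
have $w>f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:realization}]
The class $h_{i,i-1}$ is the only non-zero entry of $h$ whose row and column both lie between
$i-1$ and $2i-1$. So it is invariant. For $i\geq2$, a power of it comes from a torsion element
$\alpha$ of $\pi_{s,w}(\R)$ with
\[
\frac{s}{w}=2-\frac{1}{2^{i-1}(2^i-1)}.
\]
This exceeds $\lambda$ for large $i$. The map $r\psi$ factors through the $2$-completed sphere,
because $2=0$ in $\BP_*/I_\infty$. So $\alpha$ is not nilpotent in $\hat\pi^\R_{*,*}$. Its
equivariant realization is torsion and hence nilpotent \cite{Iri83}. A power of $\alpha$ is the
required element.
\end{proof}

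Table \ref{tab:examples} lists some non-nilpotent classes in $E_+$, $A_+$, and $D^G$. Each gives
a non-nilpotent element of $\pi_+(k)$ in a multiple of the indicated degree, over the indicated
fields of characteristic different from $p$. The classes $\beta_{p^j/p^j}$ are non-nilpotent by
a theorem of Ravenel \cite[Section 6.4]{Rav86}.

\begin{table}[h]
\caption{Some classes with a power in the image of $\pi_+(k)$}
\label{tab:examples}
\begin{tabular}{llll}
\toprule
$p$ & class & $(s,w)$ & fields\\
\midrule
$2$ & $\alpha_{2j+1}$, $j\geq1$ & $(4j+1,\ 2j+1)$ & not formally real\\
$2$ & $d_0$ & $(32,18)$ & all\\
$2$ & $e_0$ & $(38,21)$ & all\\
$2$ & $g$ & $(44,24)$ & all\\
$2$ & $h_{i,i-1}$, $i\geq2$ & $(2^i(2^i-1)-1,\ 2^{i-1}(2^i-1))$ & all\\
odd & $\beta_{p^j/p^j}$, $j\geq0$ & $(2p^{j+1}(p-1)-2,\ p^{j+1}(p-1))$ & all\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
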